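# Holomorphic foliations with small singular set are completely integrable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a germ of holomorphic foliation of codimension $q$ whose singular set has codimension at least $q+2$ is defined by a holomorphic map to $\mathbb C^q$. This extends Malgrange's codimension-one theorem to every codimension, with the optimal bound and no hypothesis on the conormal sheaf. It follows that isolated singularities occur only in dimension one or codimension one, which solves a problem of Cerveau and Lins Neto. We also prove that a holomorphic foliation transverse to a sphere has dimension one, answering a question of Ito and Scárdua. Finally, we prove Beauville's generalized Bondal conjecture for the top degeneracy locus of a projective Poisson manifold.

## 1. Introduction

A holomorphic foliation $\mathcal F$ of dimension $p$ and codimension $q=n-p$ on a complex $n$-manifold, with $0<p<n$, is a coherent subsheaf of rank $p$ of the tangent sheaf that is closed under the Lie bracket and has torsion-free quotient. Its singular set $\operatorname{Sing}\mathcal F$ is the locus where it is not a subbundle. Its *conormal sheaf* consists of the 1-forms that annihilate it.

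### Previous results

The basic existence theorem for first integrals at a singular point is the following.

**Malgrange's theorem** ([M1], [M2]; see [CL, §2.3] for this formulation). *Let $\omega_1,\dots,\omega_q$ be germs of holomorphic 1-forms and put $\eta=\omega_1\wedge\dots\wedge\omega_q$. Suppose that $d\omega_j\wedge\eta=0$ for all $j$ and that the zero set of $\eta$ has codimension at least 3. Then $\eta=u\,df_1\wedge\dots\wedge df_q$, where the $f_j$ are holomorphic and $u$ is a unit.*

For $q=1$ this covers every foliation whose singular set has codimension at least 3. For $q\ge2$ it requires the conormal sheaf to be free. That hypothesis often fails, and the conclusion can then fail too [CL]. Ribón [R] points to this obstacle, and constructs first integrals from topological assumptions on the leaves instead.

Without freeness, even the possible dimensions of the singular set were unknown. The Baum–Bott residue theorem [BB] gives a component of dimension at least $p-1$ under global hypotheses, for example on $\mathbb P^n$. For germs, Cerveau and Lins Neto asked [CL, Problem 1]:

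> Is there a germ of codimension two foliation with an isolated singularity at the origin of $\mathbb C^4$?

They excluded homogeneous examples, and they noted that non-integrable plane fields with an isolated singularity do exist. The problem is recorded as open in [R].

### New results

**Theorem A.** *Let $\mathcal F$ be a germ at $0\in\mathbb C^n$ of holomorphic foliation of codimension $q$, with*
$$\operatorname{codim}\operatorname{Sing}\mathcal F\ge q+2 .$$
*Then there is a holomorphic germ $f=(f_1,\dots,f_q):(\mathbb C^n,0)\to(\mathbb C^q,0)$ such that $df_1,\dots,df_q$ is a basis of the conormal sheaf. The map $f$ is flat, its fibres are normal, and its critical set is $\operatorname{Sing}\mathcal F$.*

The case $q=1$ is Malgrange's. The bound is optimal for all $p$ and $q$: the product of $\mathbb C^{p-1}$ with the radial foliation of $\mathbb C^{q+1}$ is singular in codimension $q+1$ and has no nonconstant holomorphic first integral.

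**Theorem B.** *For any holomorphic foliation of dimension $p$ and codimension $q$ on a complex manifold, every irreducible component of the singular set has dimension at least $\min(p,q)-1$. This is optimal for all $p,q$. In particular, an isolated singularity can occur only if $p=1$ or $q=1$.*

So the answer to Cerveau and Lins Neto is no. Theorem B also shows that the foliations in Theorems 1–3 of [R], which have an isolated singularity and $q\ge2$, are all one-dimensional. Hence the linear models of [R, Theorem 4] exhaust the topologically completely integrable germs of codimension at least 2 that have an isolated separatrix.

The next result concerns a question of Ito and Scárdua, stated as open in [S, Question 11.2.8]: can a codimension-one foliation be transverse to a sphere in $\mathbb C^n$, $n\ge3$? They proved that $n$ would have to be even [IS1], and they excluded such foliations under additional hypotheses (see [IS2]). We settle the question in every codimension.

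**Theorem C.** *If a nonsingular holomorphic foliation of dimension $p$, $0<p<n$, is defined near the unit sphere of $\mathbb C^n$ and is transverse to it, then $p=1$.*

Finally, consider a holomorphic Poisson structure of generic rank $2r>0$ on a connected manifold $M$, and let $D$ be the locus where its rank drops. If $M$ is Fano, then $D$ has a component of dimension at least $2r-1$ (Polishchuk [P]; see [Be]). Beauville's generalized Bondal conjecture [Be, Conjecture 5] predicts the same on every projective manifold, provided $D\neq\emptyset$. Druel [D, §7] proved special cases.

**Theorem D.**

(a) *If $\dim M\ne2r+1$, then every irreducible component of $D$ has dimension at least $2r-1$. No compactness is needed.*

(b) *If $M$ is projective, of any dimension, and $D\ne\emptyset$, then $D$ has a component of dimension at least $2r-1$.*

The exception in (a) is necessary, as $\mathfrak{sl}_2^*$ shows. We make no claim about the lower degeneracy loci, which the conjecture also covers.

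### Method

We consider the formal graph of the relation "$x$ and $y$ lie on the same leaf" along the regular part of the diagonal. Its first-order model is the total space of the tangent bundle of $\mathcal F$, of dimension $n+p$. The part of the closure of this space lying over $\operatorname{Sing}\mathcal F$ has dimension at most $(p-2)+n$, so it has codimension at least two. This lets us extend the graph across the singular set.

The fibre of the extended graph over $x=0$ is too large to lie in $\operatorname{Sing}\mathcal F$. Expanding at a point of this fibre where $\mathcal F$ is regular gives formal first integrals, and these show that the conormal sheaf is free. Malgrange's theorem then gives convergent first integrals.

Controlling a formal graph through its associated graded ring is an idea from the algebraicity theorems of Bogomolov–McQuillan [BM] and Bost [Bo]. Obtaining first integrals from a transversal to a separatrix follows Moussu [Mo] and Ribón [R]. The Taylor homomorphism in §2.5 is the device behind Zariski's lemma on derivations.

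## 2. Proof of Theorem A

Let $R=\mathbb C\{x_1,\dots,x_n\}$, with maximal ideal $\mathfrak m$ and fraction field $K$. It is an excellent regular local ring. Put
$$\Theta=\bigoplus_k R\,\partial_k,\qquad \Omega=\bigoplus_k R\,dx_k .$$
Let $T\subset\Theta$ and $N\subset\Omega$ be the tangent and conormal modules of $\mathcal F$, and let $T_K=K\otimes T$. By the classical Frobenius theorem we may assume that $0$ is a singular point.

The line $\bigwedge^pT_K$ has a generator $\sum_{|I|=p}\pi_I\,\partial_I$ whose coefficients $\pi_I\in R$ have no common factor. The ideal $\mathfrak a$ generated by the $\pi_I$ defines the singular set. The hypothesis is therefore
$$\operatorname{ht}\mathfrak a\ge q+2,\qquad\text{equivalently}\qquad \dim R/\mathfrak a\le p-2. \tag{1}$$

Call a $p$-element subset $I\subset\{1,\dots,n\}$ a *chart* if $\pi_I\neq0$, and put $R_I=R[1/\pi_I]$. For each chart, $T_K$ has a unique basis of the form
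$$v_i^I=\partial_i+\sum_{j\notin I}a^I_{ij}\,\partial_j\qquad(i\in I).$$
By Cramer's rule, $\pi_Ia^I_{ij}\in R$. These vector fields commute, because their brackets lie in $T_K$ and have no component along $\partial_i$ for $i\in I$.

For $j\notin I$ put $\eta_j^I=dx_j-\sum_{i\in I}a^I_{ij}\,dx_i$. If a form $\alpha=\sum_k\alpha_k\,dx_k$ with coefficients in a $K$-algebra annihilates $T$, then
$$\alpha=\sum_{j\notin I}\alpha_j\,\eta^I_j. \tag{2}$$

### 2.1. The formal graph

Introduce variables $\xi=(\xi_1,\dots,\xi_n)$ and put $y=x+\xi$. For $a\in K$ write
$$a(y)=\sum_\beta(\partial^\beta a)\,\frac{\xi^\beta}{\beta!}\in K[[\xi]].$$
The map $a\mapsto a(y)$ is a ring homomorphism. It sends $R$ into $R[[\xi]]$ and $R_I$ into $R_I[[\xi]]$. Let $\varepsilon:K[[\xi]]\to K$ be evaluation at $\xi=0$.

Let $\partial_k$ act on $K[[\xi]]$ coefficientwise. A vector field $v=\sum a_k\partial_k$, with $a_k\in K$, gives two derivations of $K[[\xi]]$:
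$$v'=\sum_k a_k\Big(\partial_k-\frac{\partial}{\partial\xi_k}\Big),\qquad v''=\sum_k a_k(y)\frac{\partial}{\partial\xi_k}.$$
They represent $v$ acting on $x$ and on $y$ respectively. The derivation $v'$ restricts to $v$ on $K$ and kills every $a(y)$. The derivation $v''$ kills $K$ and sends $a(y)$ to $(va)(y)$. Directly from the definitions,
$$[v',w'']=0,\qquad [v'',w'']=[v,w]'',\qquad \varepsilon(v'g)+\varepsilon(v''g)=v(\varepsilon g).$$

Define
$$\mathfrak J=\{g\in K[[\xi]]:\ \varepsilon(w_1''\cdots w_m''g)=0\ \text{ for all } m\ge0,\ w_1,\dots,w_m\in T_K\}.$$
By the Leibniz rule this is an ideal, and it is contained in $(\xi)$. For $v\in T_K$ it is clearly stable under $v''$. It is also stable under $v'$: if $g\in\mathfrak J$ and $W=w_1''\cdots w_m''$, then
$$\varepsilon(Wv'g)=\varepsilon(v'Wg)=v(\varepsilon Wg)-\varepsilon(v''Wg)=0.$$
So, for $v\in T_K$, both $v'$ and $v''$ act on the local ring
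$$\Lambda=K[[\xi]]/\mathfrak J .$$
Denote its maximal ideal by $\mathfrak n$, and write $\xi_I=(\xi_i)_{i\in I}$.

**Lemma 1.** *For every chart $I$, the natural map $K[[\xi_I]]\to\Lambda$ is an isomorphism. Under it, the image $B_I$ of $R_I[[\xi]]$ in $\Lambda$ equals $R_I[[\xi_I]]$. Moreover,*
$$\xi_j\equiv\sum_{i\in I}a^I_{ij}\,\xi_i\pmod{\mathfrak n^2}\qquad(j\notin I).$$

*Proof.* The derivations $\delta_i=(v_i^I)''$, $i\in I$, commute. Hence
$$\Phi(g)=\sum_{\beta\in\mathbb N^I}\varepsilon(\delta^\beta g)\,\frac{\xi_I^\beta}{\beta!}$$
defines a $K$-algebra homomorphism $K[[\xi]]\to K[[\xi_I]]$. On the subring $K[[\xi_I]]$ we have $\delta_i=\partial/\partial\xi_i$, so $\Phi$ is the identity there.

Every product $w_1''\cdots w_m''$ with $w_l\in T_K$ is a linear combination of the $\delta^\beta$, with coefficients in $K[[\xi]]$ on the left. Therefore $\ker\Phi=\mathfrak J$, which proves the first assertion. The second holds because the $\delta_i$ preserve $R_I[[\xi]]$. The third follows by computing the linear part of $\Phi(\xi_j)$. ∎

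Let $A$ be the image of $R[[\xi]]$ in $\Lambda$. It is a Noetherian local ring. Put
$$B=\bigcap_{I\text{ a chart}}B_I,\qquad\text{so that}\qquad R\subset A\subset B\subset\Lambda .$$

### 2.2. Finiteness

**Lemma 2.** *$B$ is a finite $A$-module.*

*Proof.* Let $\zeta_k$ be the class of $\xi_k$ in the degree-one part of $\operatorname{gr}\Lambda=\bigoplus_m\mathfrak n^m/\mathfrak n^{m+1}$, and put
$$H=R[\zeta_1,\dots,\zeta_n]\subset\operatorname{gr}\Lambda .$$
By Lemma 1, for every chart $I$ the ring $\operatorname{gr}\Lambda$ is the polynomial ring $K[\zeta_I]$, and $H[1/\pi_I]=R_I[\zeta_I]$. In particular $H$ is a domain whose fraction field has transcendence degree $p$ over $K$.

Filter $B$ by the ideals $B\cap\mathfrak n^m$. The initial form of an element of $B_I=R_I[[\xi_I]]$ lies in $R_I[\zeta_I]$. Thus
$$H\subset\operatorname{gr}B\subset\bigcap_I H[1/\pi_I]. \tag{3}$$

Let $\overline H$ be the normalization of $H$. It is finite over $H$ because $R$ is excellent. Let $\mathfrak Q$ be a prime of $\overline H$ containing $\mathfrak a$, and put $\mathfrak p=\mathfrak Q\cap R$. The residue field $\kappa(\mathfrak Q)$ is algebraic over the field generated by $\kappa(\mathfrak p)$ and the images of $\zeta_1,\dots,\zeta_n$. So its transcendence degree over $\kappa(\mathfrak p)$ is at most $n$. The dimension formula [Mat, Theorem 15.6] and (1) give
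$$\operatorname{ht}\mathfrak Q=\operatorname{ht}\mathfrak p+p-\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(\mathfrak Q)\ \ge\ (q+2)+p-n=2 .$$

Hence every height-one prime of $\overline H$ omits some $\pi_I$. A normal Noetherian domain is the intersection of its localizations at height-one primes, so (3) gives $\operatorname{gr}B\subset\overline H$. Therefore $\operatorname{gr}B$ is a finite $H$-module.

Choose $b_1,\dots,b_s\in B$ whose initial forms, of degrees $d_1,\dots,d_s$, generate $\operatorname{gr}B$ over $H$. For any $b\in B\cap\mathfrak n^m$ there are homogeneous polynomials $c_l\in R[\xi]$ of degree $m-d_l$ (zero if $m<d_l$) such that
$$b-\sum_l c_lb_l\in B\cap\mathfrak n^{m+1}.$$
Iterate this and sum the coefficients in $R[[\xi]]$. Since $\bigcap_m\mathfrak n^m=0$, we obtain $b\in\sum_l Ab_l$. ∎

### 2.3. A point of the graph with $x=0$ and $y$ regular

**Lemma 3.** *There are a prime ideal $\mathfrak P\subset B$ and a chart $I$ such that $\mathfrak m\subset\mathfrak P$ and $\pi_I(y)\notin\mathfrak P$.*

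*Proof.* The ideal $\mathfrak d=(\xi)A$ is prime, with $A/\mathfrak d=R$. The localization $A_{\mathfrak d}$ is a subring of $\Lambda$ containing $K$ and all the $\xi_k$. Hence $A_{\mathfrak d}/\mathfrak d^mA_{\mathfrak d}\to\Lambda/\mathfrak n^m$ is surjective for every $m$. Comparing Hilbert–Samuel functions gives $\operatorname{ht}\mathfrak d\ge\dim\Lambda=p$. Thus $\dim A\ge n+p$, and since $\mathfrak m$ has $n$ generators,
$$\dim A/\mathfrak mA\ge p .$$

The ring $A/\mathfrak mA$ is a quotient of $R[[\xi]]/\mathfrak mR[[\xi]]=\mathbb C[[\xi]]$. In $\mathbb C[[\xi]]$ the element $\pi_I(y)$ becomes the Taylor series $\pi_I(\xi)$. By (1), the quotient of $\mathbb C[[\xi]]$ by all these series has dimension at most $p-2$. So some prime of $A$ contains $\mathfrak m$ and omits some $\pi_I(y)$. By Lemma 2 and lying over, it is the contraction of a prime of $B$. ∎

Fix such a $\mathfrak P$ and $I$ for the rest of the proof. The element $\pi_I(y)$ is a unit of $\Lambda$, and we put
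$$C=B[1/\pi_I(y)]\subset\Lambda .$$

### 2.4. Differentiating with respect to $x$

Let $J$ be any chart. The commuting derivations $\partial_k-\partial/\partial\xi_k$, $1\le k\le n$, preserve the subrings $K[[\xi_J]]$ and $R_J[[\xi_J]]$ of $K[[\xi]]$. Transport them to $\Lambda$ by the isomorphism $K[[\xi_J]]\cong\Lambda$. This gives commuting derivations $D_1^J,\dots,D_n^J$ of $\Lambda$ which preserve $B_J$ and satisfy
$$D_k^J|_K=\partial_k,\qquad D_k^J(y_i)=0\quad(i\in J).$$

Any derivation of $\Lambda$ maps $\mathfrak n^m$ into $\mathfrak n^{m-1}$. It is therefore determined by its restriction to $K$ and its values on the $y_i$, for $i$ in any one chart. Comparing these data gives two identities. First, for any charts $J_1,J_2$,
$$D_k^{J_1}=D_k^{J_2}-\sum_{i\in J_1}D_k^{J_2}(y_i)\,(v_i^{J_1})''. \tag{4}$$
Second, for $v=\sum a_k\partial_k\in T_K$,
$$\sum_k a_kD_k^J=v'. \tag{5}$$

**Lemma 4.** *The derivations $D_k^I$ preserve $C$.*

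*Proof.* Let $J$ be any chart. The derivation $\pi_I(y)(v_i^I)''=(\pi_Iv_i^I)''$ has coefficients in $R[[\xi]]$. It therefore preserves $R_J[[\xi]]$, and hence $B_J$. By (4) with $(J_1,J_2)=(I,J)$, the derivation $\pi_I(y)D_k^I$ preserves $B_J$. Since $J$ is arbitrary, it preserves $B$. Thus $D_k^I(B)\subset C$, and the quotient rule finishes the proof. ∎

For a chart $J$ and $1\le j\le n$, put
$$\theta_j^J=\sum_kD_k^J(y_j)\,dx_k\in\Lambda\otimes_R\Omega .$$
We have $\theta_j^J=0$ for $j\in J$. All these forms annihilate $T$, by (5) and the equality $v'(y_j)=0$.

**Lemma 5.** *Every $\alpha\in N$ can be written as $\alpha=\sum_{j\notin I}c_j\,\theta_j^I$ with $c_j\in B$.*

*Proof.* Let $J$ be any chart. By (2),
$$\theta_j^J=\sum_{l\notin J}D_l^J(y_j)\,\eta_l^J .$$
For $l\notin J$, the derivation $D_l^J$ acts coefficientwise on $B_J=R_J[[\xi_J]]$. In this ring $y_j=x_j+\xi_j$, where $\xi_j$ has zero constant term. So the matrix $\big(D_l^J(y_j)\big)_{j,l\notin J}$ has the identity as its constant term, and it is invertible over $B_J$.

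It follows that the $\theta_j^J$, $j\notin J$, are linearly independent over $\Lambda$. By (2), it also follows that $\alpha$ is a $B_J$-linear combination of them.

Now apply (4), with $(J_1,J_2)=(J,I)$, to $y_j$ for $j\notin J$. We get
$$\theta_j^J=\theta_j^I-\sum_{i\in J}a_{ij}^J(y)\,\theta_i^I ,$$
and $a_{ij}^J(y)\in B_J$. Hence $\alpha=\sum_{j\notin I}c_j\theta_j^I$ with $c_j\in B_J$.

The $\theta_j^I$, $j\notin I$, are linearly independent over $\Lambda$, so the $c_j$ do not depend on $J$. They therefore lie in $\bigcap_JB_J=B$. ∎

### 2.5. Conclusion

Let $L$ be the fraction field of $B/\mathfrak P$. By Lemma 3, reduction modulo $\mathfrak P$ extends to a homomorphism $C\to L$, $c\mapsto[c]$, which sends $a\in R$ to $a(0)$. By Lemma 4 we can define
$$\tau:C\to L[[x]],\qquad \tau(c)=\sum_{\beta\in\mathbb N^n}\big[(D^I)^\beta c\big]\,\frac{x^\beta}{\beta!}.$$
This is a ring homomorphism, and $\tau\circ D_k^I=\partial_k\circ\tau$. Its restriction to $R$ is the natural inclusion $\mathbb C\{x\}\subset L[[x]]$.

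For $j\notin I$ put $g_j=\tau(y_j)$. Applying $\tau$ to the coefficients of $\theta_j^I$ gives $dg_j$. So the $q$ forms $dg_j$ annihilate $T$. By Lemma 5, their $L[[x]]$-span contains $N$.

The extension $R\subset L[[x]]$ is flat [Mat, Theorem 23.1]. Also, $N$ is the kernel of the map $\Omega\to R^s$ given by evaluation on a finite set of generators of $T$. Hence $L[[x]]\otimes_RN$ is exactly the annihilator of $T$ in $L[[x]]\otimes_R\Omega$. We conclude that
$$L[[x]]\otimes_RN=\sum_{j\notin I}L[[x]]\,dg_j .$$
Reducing modulo $(x)$ gives $\dim_{\mathbb C}N/\mathfrak mN\le q$. By Nakayama's lemma $N$ is generated by $q$ elements. Since it has rank $q$, **the module $N$ is free.**

Let $\omega_1,\dots,\omega_q$ be a basis of $N$. It is a basis of the conormal sheaf near $0$, so $\eta=\omega_1\wedge\dots\wedge\omega_q$ vanishes exactly on $\operatorname{Sing}\mathcal F$. This set has codimension at least $q+2\ge3$, and involutivity gives $d\omega_j\wedge\eta=0$. By Malgrange's theorem,
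$$\eta=u\,df_1\wedge\dots\wedge df_q$$
with $u$ a unit, and we may take $f_j(0)=0$. The $df_j$ belong to $N$, and their matrix in the basis $(\omega_j)$ has determinant $u^{-1}$. So they form a basis of $N$, and the critical set of $f$ is $\operatorname{Sing}\mathcal F$.

Every component of a fibre of $f$ has dimension at least $p$, so it meets the locus where $f$ is a submersion. The fibres thus have pure dimension $p$, and $f$ is flat. They are complete intersections that are smooth in codimension one, hence normal. This proves Theorem A. ∎

## 3. The dimension of the singular set

*Proof of Theorem B.* Let $Z$ be a component of the singular set with $\dim Z\le p-2$. Apply Theorem A at a point of $Z$ that lies on no other component. Near that point, $Z$ is the zero set of the maximal minors of a $q\times n$ Jacobian matrix. A nonempty set of this form has codimension at most $n-q+1$ [Mat, Theorem 13.10]. So $\dim Z\ge q-1$.

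The radial example of §1 has a singular set of dimension $p-1$. The foliation defined by the map
$$(x_1,\dots,x_{q-1},\ x_q^2+\dots+x_n^2)$$
has a singular set of dimension $q-1$. Hence the bound is optimal. ∎

Let $\mathbb B$ be the open unit ball of $\mathbb C^n$ and $\mathbb S$ its boundary. Theorem B gives a Hartogs theorem for nonsingular foliations.

**Corollary 6.** *A nonsingular holomorphic foliation defined near $\mathbb S$ extends to a foliation near $\overline{\mathbb B}$ with finitely many singular points. If $p,q\ge2$, the extension is nonsingular.*

*Proof.* On a spherical shell around $\mathbb S$, choose a meromorphic basis $v_i^I$ as in §2. By Levi's extension theorem, its coefficients extend meromorphically to a ball containing $\overline{\mathbb B}$. The extended vector fields still commute, so they define a foliation. Its singular set is a compact analytic subset of $\mathbb B$, hence finite. If $p,q\ge2$, it is empty by Theorem B. ∎

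## 4. Foliations transverse to a sphere

We prove Theorem C. Suppose that $p\ge2$, so that $n\ge3$, and extend $\mathcal F$ by Corollary 6. Transversality means that
$$z\notin(T_z\mathcal F)^\perp\qquad\text{for all } z\in\mathbb S, \tag{6}$$
where $\perp$ denotes the Hermitian orthogonal complement.

### 4.1. The case $q\ge2$

The extension is nonsingular, so $(T\mathcal F)^\perp$ is a continuous vector bundle on the contractible space $\overline{\mathbb B}$. It has a section of unit length, which is a continuous map $\overline{\mathbb B}\to\mathbb S$. By Brouwer's theorem this map has a fixed point. That contradicts (6).

### 4.2. The case $q=1$

Line bundles on a ball are trivial. So $\mathcal F$ is defined near $\overline{\mathbb B}$ by a form $\omega=\sum a_j\,dz_j$ with finitely many zeros. By (6), the vectors $a(z)=(a_1(z),\dots,a_n(z))$ and $\bar z$ are linearly independent for $z\in\mathbb S$.

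**Step 1: there is a Morse singularity.** This step follows [IS1]. As maps $\mathbb S\to\mathbb C^n\setminus\{0\}$, $a$ and $\bar z$ are linearly homotopic, so $a$ has degree $(-1)^n$. This degree is also the number of zeros of $a$ in $\mathbb B$, counted with their positive multiplicities. Hence $n$ is even and $a$ has exactly one zero $z_0$, which is simple.

By Malgrange's theorem and the Morse lemma, there are coordinates $w$ centred at $z_0$ in which $\mathcal F$ is defined by $d(w_1^2+\dots+w_n^2)$.

We now study divergences of vector fields tangent to $\mathcal F$. Transversality will show that they satisfy only finitely many independent linear conditions, while the Morse point imposes infinitely many.

**Step 2: finitely many conditions.** Let $H^2\subset L^2(\mathbb S)$ be the Hardy space, and let $\Pi$ be the orthogonal projection onto it. For a continuous function $\varphi$ on $\mathbb S$, let $\mathsf T_\varphi h=\Pi(\varphi h)$ be the Toeplitz operator on $H^2$. By Coburn's theorem [C], $\mathsf T_\varphi\mathsf T_\psi-\mathsf T_{\varphi\psi}$ is compact for all continuous $\varphi,\psi$.

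The functions $\varphi_{ij}=a_i\bar z_j-a_j\bar z_i$, $i<j$, have no common zero on $\mathbb S$. Put $\psi_{ij}=\overline{\varphi_{ij}}\big/\sum_{k<l}|\varphi_{kl}|^2$. Then $\sum\mathsf T_{\varphi_{ij}}\mathsf T_{\psi_{ij}}$ is the identity plus a compact operator. Therefore
$$V=\sum_{i<j}\mathsf T_{\varphi_{ij}}H^2\quad\text{has finite codimension in }H^2. \tag{7}$$

The monomials form an orthogonal basis of $H^2$, with $\|z^\beta\|^2=(n-1)!\,\beta!/(n-1+|\beta|)!$ for the normalized measure. This gives
$$\mathsf T_{\bar z_j}z^\beta=\frac{1}{n-1+|\beta|}\,\frac{\partial z^\beta}{\partial z_j}.$$
Put $E=n+\sum_k z_k\,\partial/\partial z_k$. Then $E\,\mathsf T_{\bar z_j}=\partial/\partial z_j$ on polynomials, and by continuity as maps $H^2\to\mathcal O(\mathbb B)$. So for $h\in H^2$,
$$E\,\mathsf T_{\varphi_{ij}}h=\frac{\partial(a_ih)}{\partial z_j}-\frac{\partial(a_jh)}{\partial z_i}=\operatorname{div}\Big(ha_i\frac{\partial}{\partial z_j}-ha_j\frac{\partial}{\partial z_i}\Big).$$
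Thus every element of $E(V)$ is the divergence of a holomorphic vector field on $\mathbb B$ tangent to $\mathcal F$.

**Step 3: infinitely many conditions.** Near $z_0$ write $dz_1\wedge\dots\wedge dz_n=\mu\,dw_1\wedge\dots\wedge dw_n$, and put $\Delta=\sum_k\partial^2/\partial w_k^2$. For a holomorphic germ $g$ at $z_0$ and $m\ge0$, define
$$\lambda_m(g)=\big(\Delta^m(\mu g)\big)(z_0).$$

Let $v$ be a germ of vector field at $z_0$ tangent to $\mathcal F$. By exactness of the Koszul complex of $w_1,\dots,w_n$, we can write $\mu v=\sum h_{ij}\rho_{ij}$, where
$$\rho_{ij}=w_i\frac{\partial}{\partial w_j}-w_j\frac{\partial}{\partial w_i}.$$
The $\rho_{ij}$ have divergence zero in the coordinates $w$, so
$$\mu\operatorname{div}_zv=\operatorname{div}_w(\mu v)=\sum\rho_{ij}(h_{ij}).$$
Each $\rho_{ij}$ commutes with $\Delta$ and vanishes at $z_0$. Hence $\lambda_m(\operatorname{div}_zv)=0$ for all $m$.

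By Step 2, all the functionals $\lambda_m\circ E$ on $H^2$ vanish on $V$. They are linearly independent: $\lambda_m$ has order exactly $2m$, polynomials realize all finite jets at $z_0$, and $E$ is bijective on polynomials. This contradicts (7) and proves Theorem C. ∎

## 5. Poisson structures

We prove Theorem D. Let $\sigma$ be the Poisson bivector, $n=\dim M$ and $q=n-2r$. Then $D=\{\sigma^r=0\}$. If $q=0$, then $D$ is empty or a hypersurface, and there is nothing to prove. Assume $q\ge1$. The saturation of the image of $\sigma:\Omega^1_M\to T_M$ is then a foliation $\mathcal F$ of dimension $2r$ and codimension $q$.

*Proof of (a).* Suppose that $D$ has a component of dimension at most $2r-2$. Work at a point of it that lies on no other component, with the notation of §2. There $\operatorname{codim}D\ge q+2\ge3$. So the coefficients of $\sigma^r$ have no common factor, and $D=\operatorname{Sing}\mathcal F$.

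Take $f$ as in Theorem A and consider the complex
$$0\longrightarrow R^q\xrightarrow{\ (df)^t\ }\Omega\xrightarrow{\ \sigma\ }\Theta\xrightarrow{\ df\ }R^q .$$
Its maps have generic ranks $q$, $2r$ and $q$. Each drops rank exactly on $D$, which has codimension at least 3. By the Buchsbaum–Eisenbud exactness criterion [BE], the complex is a free resolution of $\operatorname{coker}(df)$.

This cokernel is nonzero and has support $D$. Over a regular local ring, the codimension of the support of a nonzero finite module is at most its projective dimension. Hence
$$q+2\le\operatorname{codim}D\le3,$$
which forces $q=1$. ∎

*Proof of (b).* By (a), it remains to exclude the case where $q=1$ and $D$ is nonempty of codimension at least 3. In that case $D=\operatorname{Sing}\mathcal F$, and $\sigma^r$ trivializes the determinant of the tangent sheaf of $\mathcal F$. So $\mathcal F$ has trivial canonical bundle, and its normal line bundle is $K_M^{-1}$.

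We use the structure theorem of Loray, Pereira and Touzet [LPT] for codimension-one foliations with trivial canonical bundle on projective manifolds. It gives two alternatives:

1. After a finite étale cover, $\mathcal F$ is the pull-back, by the projection from a product, of a foliation with trivial tangent sheaf. In particular, the tangent sheaf of $\mathcal F$ is locally free.
2. A rational curve tangent to $\mathcal F$ passes through a general point of $M$.

In the first case, take $f$ as in Theorem A at a point of $D$. Then $0\to T\to\Theta\xrightarrow{df}R$ is a free resolution of length two of a nonzero module supported on $D$. This contradicts $\operatorname{codim}D\ge3$.

In the second case, cover $D$ by finitely many open sets, each carrying a first integral as in Theorem A whose only critical value is $0$. An irreducible tangent curve that meets $D$ lies locally in one of the zero fibres. Its part outside $D$ therefore lies in one of countably many leaves.

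Consequently, a tangent rational curve $\Gamma$ through a point outside a set of measure zero avoids $D$. We may also assume that $\Gamma$ is free [K, II.3.11], so that $-K_M\cdot\Gamma\ge2$. But the normal bundle $K_M^{-1}$ carries Bott's flat connection along leaves, so it has degree zero on $\Gamma$. This contradiction proves (b). ∎
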